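# A short proof of the low-density limit for the quantum Lorentz gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the averaged Wigner measure of a quantum particle among Poisson scatterers in $\mathbb R^3$ converges, in the Boltzmann–Grad limit, to the solution of the linear Boltzmann equation with the full quantum cross section. This is a theorem of Eng–Erdős and Mikkelsen. We replace their diagrammatic expansions by one explicit approximate solution of a resolvent equation. The proof also removes the assumptions that the potential is small and that the initial data are smooth.

## 1. Introduction

### The theorem

Let $V\in\mathcal S(\mathbb R^3)$ with $V\ge0$; any coupling constant is absorbed in $V$. Let $\mathcal X$ be a Poisson process of intensity $\rho>0$ in $\mathbb R^3$. Define the form sum

$$H_\hbar=-\frac{\hbar^2}{2}\Delta_X+\sum_{z\in\mathcal X}V\Big(\frac{X-\hbar^{2/3}z}{\hbar}\Big),\qquad\text{and put}\quad \varphi_\hbar(t)=e^{-itH_\hbar/\hbar}\varphi_\hbar .$$

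Inner products are antilinear in the first argument, and $\mathrm{Op}_\hbar$ is the Weyl quantisation. A bounded family $\varphi_\hbar\in L^2(\mathbb R^3)$ has *Wigner measure* $\mu_0$ if $\langle\varphi_\hbar,\mathrm{Op}_\hbar(a)\varphi_\hbar\rangle\to\int a\,d\mu_0$ as $\hbar\to0$ for all $a\in\mathcal S(\mathbb R^6)$. Such a measure is finite and positive.

The linear Boltzmann equation is

$$\partial_t\mu+p\cdot\nabla_X\mu=\int\big[\Sigma(p,q)\mu(X,q)-\Sigma(q,p)\mu(X,p)\big]\,dq,\tag{1}$$

$$\Sigma(p,q)=(2\pi)^4\rho\,\delta(\tfrac12|p|^2-\tfrac12|q|^2)\,|\hat T(p,q)|^2 ,$$

where $\hat T$ is the $T$-matrix of $-\frac12\Delta+V$. In terms of the scattering amplitude $f$, recalled in Section 2, $\hat T(k\omega',k\omega)=-(2\pi)^{-2}f(\omega',\omega)$ for $k>0$ and $\omega,\omega'\in S^2$.

Thus (1) is the forward equation of a random flight. The momentum $P_t$ starts at $p$ and jumps from $k\omega$ to $k\omega'$ at rate $\rho k|f(\omega',\omega)|^2d\omega'$. It is constant if $p=0$. Put $X_t=\int_0^tP_\tau\,d\tau$. The solution of (1) with initial datum $\mu_0$ is given by

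$$\int a\,d\mu_t=\int\mathbf E_p\,a(X+X_t,P_t)\,d\mu_0(X,p).\tag{2}$$

Expanding (2) in the number of jumps gives the usual collision series.

**Theorem 1.** *Let $(\varphi_\hbar)$ be a deterministic bounded family in $L^2(\mathbb R^3)$ with Wigner measure $\mu_0$, and suppose that*

$$\lim_{L\to\infty}\limsup_{\hbar\to0}\|\mathbf 1_{\{|\hbar\nabla|>L\}}\varphi_\hbar\|=0.\tag{3}$$

*Then for all $t\ge0$ and $a\in\mathcal S(\mathbb R^6)$,*

$$\mathbb E\,\langle\varphi_\hbar(t),\mathrm{Op}_\hbar(a)\varphi_\hbar(t)\rangle\longrightarrow\int a\,d\mu_t .$$

*With $\varphi_\hbar(-t)$ in place of $\varphi_\hbar(t)$, the limit is $\int a_t\,d\mu_0$, where $a_t$ solves (1) with initial datum $a$.*

### Previous results

Eng and Erdős [EE] proved the low-density limit for small radial potentials, with scatterers in a large box and modulated plane waves as initial data. Mikkelsen [M, Theorems 1.1–1.3] proved Theorem 1 under two further assumptions: $V$ is small, and the data are bounded in the semiclassical Sobolev space of order $20$ or are uniformly approximable by such data. Either condition on the data implies (3), so Theorem 1 contains all three of his theorems.

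To my knowledge these are the only proofs of the low-density limit. Both use a Duhamel expansion with stopping rules, a subdivision of time, case-by-case bounds on crossing and recollision diagrams, and a two-obstacle Born series. The paper [EE] has 75 pages, and [M] carries the expansion further, to the third recollision.

The weak-coupling limit is a different scaling. It was treated by Spohn [S] for short times and by Erdős and Yau [EY] for all times. Later approaches to weak coupling use wave packets [H1], Fock space with a potential renewed in time [B], or random matrix methods (Black, Drogin and Hernández; see [H2]). They do not treat the low-density limit.

### What is new

The main contribution is the proof. The statement is also stronger than the previous ones, since $V$ may have any size and the data need no smoothness.

Let $\varepsilon$ be the density of scatterers. We apply the resolvent, at distance of order $\varepsilon$ from the real axis, to a plane wave. To identify the result it suffices to solve the resolvent equation up to an error $o(\varepsilon)$. Our trial solution is a sum of products of damped outgoing waves, one factor per collision. Three observations control the error.

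1. **Artificial damping.** The $n$-th flight gets an extra damping rate $\eta n^2$. This beats the factor $n!$ that comes from permutations, uniformly in $\varepsilon$, and costs only $O(\eta)$. So every limit can be taken at fixed $n$, with no rate of convergence.
2. **No trapping.** By Young's inequality, all recollisions produce errors $O(\varepsilon)$. Those that are not $o(\varepsilon)$ are localised near a scatterer. They are harmless because finitely many scatterers have no bound state of positive energy.
3. **Oscillation.** In position space, all crossing terms vanish by the Riemann–Lebesgue argument.

Several ingredients have known sources. The trial solution is a version of the Foldy–Twersky approximation [F, T]. The fibration over the probability space, combined with a chaos expansion, appears in Duerinckx–Shirley [DS]; see also [B]. Approximate solutions of resolvent equations in Fock space are used for stochastic PDEs in [CGT]. Extra damping of late collisions is related to the soft partial time integration of Lukkarinen–Spohn [LS]; here the damping rates do not depend on $\varepsilon$.

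We use no result from these papers, nor from [EE] or [M]. Apart from textbook analysis, the inputs are the three facts in the next section.

## 2. Three classical facts

Write $\hat x=x/|x|$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Unmarked norms are $L^2$ norms or operator norms.

**One scatterer** ([I]; [RS, §XI.6]). For $k>0$ let $G_k$ be convolution with $e^{ik|x|}/(2\pi|x|)$. The operator $1+G_kV$ is invertible on $C_0(\mathbb R^3)$. The scattered wave
$$u(\cdot,\omega)=-(1+G_kV)^{-1}G_k(Ve^{ik\omega\cdot x})$$
solves

$$(-\tfrac12\Delta+V-\tfrac12k^2)u=-Ve^{ik\omega\cdot x}.\tag{4}$$

The scattering amplitude is

$$f(\omega',\omega)=-\frac1{2\pi}\int e^{-ik\omega'\cdot y}V(y)\big(e^{ik\omega\cdot y}+u(y,\omega)\big)\,dy .$$

It satisfies reciprocity, $f(\omega',\omega)=f(-\omega,-\omega')$. Put

$$\gamma(\omega)=-2\pi i f(\omega,\omega)=i\int V(h)\big(1+e^{-ik\omega\cdot h}u(h,\omega)\big)\,dh.\tag{5}$$

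The optical theorem states that

$$2\operatorname{Re}\gamma(\omega)=\sigma(\omega):=k\int_{S^2}|f(\omega',\omega)|^2d\omega'\ \ge0 .$$

We note some direct consequences. Since $G_kV$ is norm continuous in $k$, the functions $u$ (with values in $C_0$), $f$ and $\gamma$ are continuous in $k$. They are smooth in the directions, with bounds locally uniform in $k$. Moreover $u=-G_kq$ with $|q|\le CV$. Hence, uniformly in $\omega$ and locally uniformly in $k$,

$$|u|\le \frac C{\langle x\rangle},\qquad|(\nabla-ik\hat x)u|\le \frac C{\langle x\rangle^{2}},\qquad |x|e^{-ik|x|}u(x,\omega)-f(\hat x,\omega)\xrightarrow[|x|\to\infty]{}0.\tag{6}$$

For the middle bound, differentiate the kernel and use

$$|\widehat{x-y}-\hat x|\le 2|y|/|x-y|.\tag{7}$$

**Kato's theorem** [K]. If $U\in\mathcal S(\mathbb R^3)$ is real, then $-\frac12\Delta+U$ has no positive eigenvalue in $L^2(\mathbb R^3)$.

**Multiple Poisson integrals** [La, Lemma 3.1 and Proposition 3.2]. Let $\mathcal Z$ be a Poisson process of intensity $\varepsilon$ in $\mathbb R^3$. Let $\mathfrak h$ be the space of square-integrable functions of $\mathcal Z$, and let $W=\sum_{z\in\mathcal Z}V(z)$.

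For $g\in L^2(\mathbb R^{3n})$, not necessarily symmetric, let $I_n(g)\in\mathfrak h$ be $\varepsilon^{-n/2}$ times the $n$-fold Wiener–Itô integral of $g$ against the compensated process. We set $I_0(c)=c$. The ranges of different $I_n$ are orthogonal, and

$$\langle I_n(g'),I_n(g)\rangle=\sum_{\pi\in S_n}\int\overline{g'(z_\pi)}\,g(z)\,dz,\qquad\text{so}\quad\|I_n(g)\|\le\sqrt{n!}\,\|g\|.\tag{8}$$

Here $z_\pi=(z_{\pi(1)},\dots,z_{\pi(n)})$. Kabanov's product formula reads

$$W I_n(g)=I_n\Big(\Big(\varepsilon{\textstyle\int}V+\sum_{j=1}^nV(z_j)\Big)g\Big)+\sqrt\varepsilon\,I_{n+1}(g\otimes V)+\sqrt\varepsilon\sum_{j=1}^nI_{n-1}\Big(\int V(z_j)g\,dz_j\Big).\tag{9}$$

## 3. Reduction to plane waves

Put $X=\hbar x$ and $\psi(x)=\hbar^{3/2}\varphi_\hbar(\hbar x)$. The Hamiltonian becomes $H=-\frac12\Delta+\sum_{y\in\mathcal Y}V(x-y)$, where $\mathcal Y$ is Poisson of intensity $\varepsilon=\rho\hbar$. Replacing $(t,X)$ by $(\rho t,\rho X)$, we may assume $\rho=1$ and $\varepsilon=\hbar\le1$. The state at time $t$ is $\psi_t=e^{-itH/\varepsilon}\psi$.

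Let $D$ be the generator of translations on $\mathfrak h$, so that $(e^{ih\cdot D}\Psi)(\mathcal Z)=\Psi(\mathcal Z+h)$. For $p\in\mathbb R^3$ define the form sum

$$H_p=\tfrac12(p+D)^2+W\quad\text{on }\mathfrak h .$$

View the scatterers from the particle: $(x,\mathcal Y)\mapsto(x,\mathcal Z)$ with $\mathcal Z=x-\mathcal Y$. This change of variables preserves the measure $dx\otimes\mathbb P$. Followed by the unitary Fourier transform in $x$, it gives a unitary map from $L^2(dx\otimes\mathbb P)$ onto $L^2(\mathbb R^3_p;\mathfrak h)$.

Under this map $-i\nabla$ becomes $p+D$ and the potential becomes $W$. Comparing quadratic forms, $H$ becomes $\int^\oplus H_p\,dp$. The deterministic state $\psi$ becomes $\hat\psi(p)1$, where $1\in\mathfrak h$ is the constant function. Multiplication by $e^{i\varepsilon\xi\cdot x}$ becomes a shift in $p$. Therefore, for $b\in\mathcal S(\mathbb R^3)$ and $\xi\in\mathbb R^3$,

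$$\mathbb E\langle\psi_t,e^{i\varepsilon\xi\cdot x}b(-i\nabla)\psi_t\rangle=\int\overline{\hat\psi(p+\varepsilon\xi)}\,\hat\psi(p)\,F_\varepsilon(p)\,dp,\tag{10}$$

where

$$F_\varepsilon(p)=\big\langle e^{-itH_{p+\varepsilon\xi}/\varepsilon}1,\ b(p+D)\,e^{-itH_p/\varepsilon}1\big\rangle .$$

**Proposition 2.** *Let $F(p)=\mathbf E_p[e^{i\xi\cdot X_t}b(P_t)]$. For every sequence $\varepsilon\to0$, $p_\varepsilon\to p_*$, we have $F_\varepsilon(p_\varepsilon)\to F(p_*)$. Equivalently, $F$ is continuous and $F_\varepsilon\to F$ locally uniformly.*

**Proof of Theorem 1 from Proposition 2.** Write $a(X,p)=\int e^{i\xi\cdot X}\tilde a(\xi,p)\,d\xi$. In the variable $x$, and in operator norm,

$$\mathrm{Op}_\hbar(a)=\int e^{i\varepsilon\xi\cdot x}\tilde a(\xi,-i\nabla+\tfrac12\varepsilon\xi)\,d\xi=\int e^{i\varepsilon\xi\cdot x}\tilde a(\xi,-i\nabla)\,d\xi+O(\varepsilon).\tag{11}$$

So for Schwartz $c$, the definition of $\mu_0$ gives

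$$\ell_\varepsilon(c):=\iint\overline{\hat\psi(p+\varepsilon\xi)}\,\hat\psi(p)\,c(\xi,p)\,dp\,d\xi\longrightarrow\iint e^{i\xi\cdot X}c(\xi,p)\,d\xi\,d\mu_0(X,p).\tag{12}$$

Both sides are bounded by $C\int\sup_p|c(\xi,p)|\,d\xi$. By density, as in [LP], (12) holds for all $c\in L^1(d\xi;C_0(\mathbb R^3))$.

Take $b=\tilde a(\xi,\cdot)$ and regard $F_\varepsilon$ and $F$ as functions of $(\xi,p)$. By (10) and (11), the expectation in Theorem 1 equals $\ell_\varepsilon(F_\varepsilon)+O(\varepsilon)$. For fixed $\xi$, the $p$-integral in $\ell_\varepsilon(F_\varepsilon-F)$ is at most

$$\|\psi\|^2\sup_{|p|\le L}|F_\varepsilon-F|+2\|b\|_\infty\|\psi\|\,\|\mathbf 1_{\{|p|>L\}}\hat\psi\|$$

in modulus. It tends to zero by Proposition 2 and (3). Dominated convergence in $\xi$ gives $\ell_\varepsilon(F_\varepsilon-F)\to0$. Since $|P_t|=|p|$, we have $F\in L^1(d\xi;C_0)$. So $\ell_\varepsilon(F)\to\int a\,d\mu_t$ by (12) and (2).

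For negative times, note that complex conjugation reverses both time and momentum. The limit is therefore $\int a_t\,d\mu_0$ with $a_t(X,p)=\mathbf E_{-p}\,a(X+X_t,-P_t)$. Reciprocity gives $\Sigma(-q,-p)=\Sigma(p,q)$, and with the optical theorem it gives $\sigma(-\omega)=\sigma(\omega)$. Hence the backward Kolmogorov equation for $a_t$ is (1). ∎

**Proof of Proposition 2 when $p_*=0$.** Write $p=p_\varepsilon$, $\Psi_t=e^{-itH_p/\varepsilon}1$ and $\Psi'_t=e^{-itH_{p+\varepsilon\xi}/\varepsilon}1$. Since $W\ge0$, conservation of energy gives

$$\|(p+D)\Psi_t\|^2\le2\langle1,H_p1\rangle=|p|^2+2\varepsilon{\textstyle\int}V\to0$$

uniformly in $t$. As $b$ is Lipschitz, we may replace $b(p+D)$ by $b(0)$. The operators $H_p$ share a form domain, and each has $1$ in its domain. So

$$\tfrac{d}{dt}\langle\Psi'_t,\Psi_t\rangle=i\big\langle\Psi'_t,\big(\xi\cdot(p+D)+\tfrac12\varepsilon|\xi|^2\big)\Psi_t\big\rangle\to0$$

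uniformly in $t$. Hence $F_\varepsilon(p)\to b(0)=F(0)$. ∎

**Conventions for the rest of the paper.** Fix a sequence $\varepsilon\to0$, $p=p_\varepsilon\to p_*\ne0$, and write $p=k\omega_0$ with $|\omega_0|=1$. Put $p'=p+\varepsilon\xi$. We may assume that $|p|$ and $|p'|$ lie in a compact interval $J\subset(0,\infty)$. The constants $C$ and $C_0$ depend only on $V$ and $J$. In formulas for limits, $k,\omega_0,f,\gamma,\sigma$ are taken at $p_*$.

For $s\ge1$ define

$$K=\varepsilon^{-1}(H_p-\tfrac12k^2),\qquad R_s=(s+iK)^{-1}=\int_0^\infty e^{-st}e^{-itK}dt .$$

Then $\|R_s\|\le1/s$ and $\|KR_s\|\le1$. Our aim is to approximate $R_s1$ in norm.

## 4. One flight

For $s\ge1$ define the damped outgoing wave

$$w_s(x,\omega)=\sqrt\varepsilon\,u(x,\omega)\,m_s(x),\qquad m_s(x)=\exp\big(-\varepsilon(s+\gamma(\hat x))|x|/k\big).$$

In the next lemma, $O(\cdot)$ refers to the $L^2(dx)$ norm, uniformly in $\omega$, $h$ and $s,r\ge1$.

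**Lemma 3.**

(a) *There is a function $\varrho_s(x)\ge|w_s(x,\omega)|^2$ with*
$$\|\varrho_s\|_1\le C_0/s,\qquad\|\varrho_s\|_2\le C\varepsilon,\qquad\int\varrho_s|x|^{-2}dx\le C\varepsilon .$$

(b) *The wave is locally plane:*
$$w_s(x+h,\omega)=e^{ik\hat x\cdot h}w_s(x,\omega)+O(\sqrt\varepsilon\langle h\rangle^2).$$

(c) *We have $w_s(\cdot,\omega)\in H^2(\mathbb R^3)$ and*
$$(-\tfrac12\Delta+V-\tfrac12k^2)w_s+\sqrt\varepsilon\,Ve^{ik\omega\cdot x}=i\varepsilon(s+\gamma(\hat x))w_s+O(\varepsilon^{3/2}s).$$

(d) *Averaging over the next scatterer produces the opposite $\gamma$-term:*
$$\varepsilon\big({\textstyle\int}V\big)w_s(x,\omega)+\sqrt\varepsilon\int V(h)\,w_s(x-h,\omega)\,w_r(h,\widehat{x-h})\,dh=-i\varepsilon\gamma(\hat x)w_s(x,\omega)+O(\varepsilon^{3/2}r).$$

**Proof.** Since $\operatorname{Re}\gamma\ge0$, we have $|m_s|\le e^{-\varepsilon s|x|/k}$, and so $\varepsilon s|m_s|\le k/|x|$. Since $\gamma$ is smooth on $S^2$, differentiation gives

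$$|1-m_s|\le C\varepsilon s|x|,\qquad|\nabla m_s|\le C\min(\varepsilon s,|x|^{-1}),\qquad|\Delta m_s|\le C\varepsilon s/|x|.\tag{13}$$

By (6), the functions $u/|x|$ and $(\nabla-ik\hat x)u$ have $L^2$ norm at most $C$.

(a) Take $\varrho_s=C\varepsilon\langle x\rangle^{-2}e^{-2\varepsilon s|x|/k}$.

(b) Let $v=e^{-ik|x|}w_s$. By (13), $|\nabla v|\le\sqrt\varepsilon\,(|(\nabla-ik\hat x)u|+C|u|/|x|)$. Hence $\|v(\cdot+h)-v\|\le C\sqrt\varepsilon|h|$. Also

$$0\le|x+h|-|x|-\hat x\cdot h\le|h|^2/(2|x|).$$

So replacing $e^{ik|x+h|}$ by $e^{ik|x|+ik\hat x\cdot h}$ costs at most $C|h|^2\|v/|x|\|\le C\sqrt\varepsilon|h|^2$.

(c) Use (4) and $\hat x\cdot\nabla m_s=-\varepsilon(s+\gamma(\hat x))m_s/k$. The error equals

$$\sqrt\varepsilon\Big[Ve^{ik\omega\cdot x}(1-m_s)-(\nabla u-ik\hat xu)\cdot\nabla m_s-\tfrac12u\Delta m_s\Big],$$

which is $O(\varepsilon^{3/2}s)$ by (13). No point mass arises at $x=0$, because $\nabla m_s$ is bounded. In particular $\Delta w_s\in L^2$.

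(d) The integral term is $\varepsilon\int V(h)\,w_s(x-h,\omega)\,u(h,\widehat{x-h})\,m_r(h)\,dh$. Make three replacements in turn.

- Replace $m_r(h)$ by $1$. By (13) this costs $C\varepsilon^2r$.
- Replace $u(h,\widehat{x-h})$ by $u(h,\hat x)$. Since $u$ is Lipschitz in the direction, (7) bounds the cost by $C\varepsilon\|w_s/|x|\|\le C\varepsilon^{3/2}$.
- Replace $w_s(x-h,\omega)$ by $e^{-ik\hat x\cdot h}w_s(x,\omega)$. By (b) this costs $C\varepsilon^{3/2}$.

Now apply (5) with the direction $\hat x$. ∎

## 5. The approximate resolvent

### 5.1 The trial solution

Think of $z_1,\dots,z_n$ as the position of the particle relative to the scatterers it has visited, in order. The flights and their directions are

$$x_j=z_j-z_{j+1}\ \ (j<n),\qquad x_n=z_n,\qquad\omega_j=\hat x_j .$$

The map $z\mapsto x$ preserves Lebesgue measure, and $z_j=x_j+\dots+x_n$.

Fix $s\ge s_{\min}:=\max(1,4C_0)$ and $0<\eta\le1$, and put $s_j=s+\eta j^2$. Define

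$$g_0=1,\qquad g_n(z)=e^{-ip\cdot z_1}\prod_{j=1}^nw_{s_j}(x_j,\omega_{j-1}),\qquad\Phi=\sum_{n\ge0}I_n(g_n).$$

Let $\beta_n=\prod_{j=1}^n(C_0/s_j)^{1/2}$, with $\beta_n=1$ for $n\le0$. By Lemma 3(a),

$$\|g_n\|\le\beta_n\le\min\big(2^{-n},\ (C_0/\eta)^{n/2}/n!\big).\tag{14}$$

Thus $\sum_n n^m\sqrt{n!}\,\beta_{n-2}<\infty$ for every $m\ge 0$, and $\beta_n$ does not depend on $\varepsilon$. By (8), this justifies every exchange of $\sum_n$ and $\lim_{\varepsilon\to0}$ below. This is the only purpose of the damping $\eta j^2$.

The only recollision estimate we need is the following. For $j<n$, Young's inequality and Lemma 3(a) give

$$\sup_{z_j}\int|g_n|^2\prod_{i\ne j}dz_i\le\prod_{i<j}\|\varrho_{s_i}\|_1\cdot\|\varrho_{s_j}*\dots*\varrho_{s_n}\|_\infty\le C\varepsilon^2\beta_{n-2}^2.\tag{15}$$

Here the last two factors of the convolution are taken in $L^2$ and the others in $L^1$.

### 5.2 The residual

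The bounded map $I_n$ intertwines translations, so $D$ acts on kernels as $-i\sum_j\nabla_{z_j}=-i\nabla_{x_n}$. Put $L_0=0$. For $n\ge1$ define the self-adjoint operator

$$L_n=\tfrac12(p-i\nabla_{x_n})^2+\sum_jV(z_j)-\tfrac12k^2=e^{-ip\cdot z_1}\Big(-\tfrac12\Delta_{x_n}+\sum_jV(z_j)-\tfrac12k^2\Big)e^{ip\cdot z_1}\tag{16}$$

on $L^2(\mathbb R^{3n})$. If $g\in\operatorname{Dom}L_n$, then $I_n(g)$ lies in the domains of both $(p+D)^2$ and $W$. By (9),

$$\varepsilon KI_n(g)=I_n(L_ng)+\varepsilon\big({\textstyle\int}V\big)I_n(g)+\sqrt\varepsilon\,I_{n+1}(g\otimes V)+\sqrt\varepsilon\sum_{j=1}^nI_{n-1}\Big(\int V(z_j)g\,dz_j\Big).\tag{17}$$

Lemma 3(c) gives $g_n\in\operatorname{Dom}L_n$ and $\|L_ng_n\|\le C(n+s_n)\beta_{n-1}$. So for $g=g_n$, each term of (17) is absolutely summable over $n$. Since $K$ is closed, $\Phi\in\operatorname{Dom}K$ and

$$(s+iK)\Phi=\frac i\varepsilon\sum_{n\ge0}I_n(r_n),\tag{18}$$

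where, with $g_{-1}=0$,

$$r_n=\big(L_n-i\varepsilon s+\varepsilon{\textstyle\int}V\big)g_n+\sqrt\varepsilon\,g_{n-1}\otimes V+\sqrt\varepsilon\sum_{j=1}^{n+1}\int V(z_j)g_{n+1}\,dz_j .$$

**Lemma 4.** *We have $r_0=-i\varepsilon(s+\gamma(\omega_0))+\varepsilon^{3/2}B_0$ and, for $n\ge1$,*

$$r_n=i\varepsilon\eta n^2g_n+\varepsilon\sum_{j=1}^n\langle z_j\rangle^{-1}A_{n,j}+\varepsilon^{3/2}B_n,$$

*where $\|A_{n,j}\|\le C\beta_{n-2}$ and $\|B_n\|\le C(n+s_{n+1})\beta_{n-1}$.*

**Proof.** For $n=0$,
$$r_0=-i\varepsilon s+\varepsilon\int V(h)\big(1+e^{-ip\cdot h}u(h,\omega_0)m_{s_1}(h)\big)\,dh ,$$
and the claim follows from (5) and (13).

For $n\ge1$ write $g_n=\Pi\,w_{s_n}(x_n,\omega_{n-1})$, where $\Pi=e^{-ip\cdot z_1}\prod_{j<n}w_{s_j}(x_j,\omega_{j-1})$. We sort the terms of $r_n$ into four groups.

(i) *The terms $V(z_j)g_n$ with $j<n$.* By (15), $\|\langle z_j\rangle V(z_j)g_n\|\le C\varepsilon\beta_{n-2}$. These terms define $A_{n,j}$ for $j<n$.

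(ii) *The terms $\sqrt\varepsilon\int V(z_j)g_{n+1}\,dz_j$ with $j\le n$.* By (15) and Minkowski's inequality, each has norm at most $C\varepsilon^{3/2}\beta_{n-1}$. They go into $B_n$.

(iii) *The term $\sqrt\varepsilon\,g_{n-1}\otimes V$.* For $n\ge2$, the last factor of $g_{n-1}$ is evaluated at $z_{n-1}=x_{n-1}+x_n$. Lemma 3(b), with $x=x_{n-1}$ and $h=x_n$, gives

$$\sqrt\varepsilon\,g_{n-1}\otimes V=\Pi\,\sqrt\varepsilon\,V(x_n)e^{ik\omega_{n-1}\cdot x_n}+\varepsilon\langle z_n\rangle^{-1}A_{n,n},$$

with $\|A_{n,n}\|\le C\|\langle x\rangle^3V\|\,\beta_{n-2}$. For $n=1$ this identity holds with $A_{1,1}=0$.

(iv) *Everything else, together with the main term of (iii).* By (16), this equals $-i\varepsilon sg_n$ plus $\Pi$ times the sum of the left sides of Lemma 3(c) and (d). There $(x,\omega,s,r)$ is replaced by $(x_n,\omega_{n-1},s_n,s_{n+1})$. The two $\gamma$-terms cancel. What remains is $i\varepsilon(s_n-s)g_n=i\varepsilon\eta n^2g_n$, up to an error of norm at most $C\varepsilon^{3/2}s_{n+1}\beta_{n-1}$. This error goes into $B_n$. ∎

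### 5.3 No trapping

The terms $A_{n,j}$ contribute $O(1)$ to (18). The next lemma shows that the resolvent makes them negligible.

**Lemma 5.** *For fixed $1\le j\le n$, the operator $R_sI_n\langle z_j\rangle^{-1}:L^2(\mathbb R^{3n})\to\mathfrak h$ tends to zero in norm as $\varepsilon\to0$.*

**Proof.** We claim that for every $\theta>0$ there is a constant $C_{n,\theta}$ such that

$$\|\langle x-y_j\rangle^{-1}v\|^2\le\theta\|v\|^2+C_{n,\theta}\Big\|\Big(-\tfrac12\Delta+\sum_{i=1}^nV(x-y_i)-\tfrac12k^2\Big)v\Big\|^2\tag{19}$$

for all $v\in H^2(\mathbb R^3)$, $k\in J$ and $y_1,\dots,y_n\in\mathbb R^3$.

By translation we may take $y_j=0$. If the claim fails, there are sequences $v_m,k_m,y_i^m$ such that $\|\langle x\rangle^{-1}v_m\|=1$, $\|v_m\|^2\le1/\theta$, and the last norm in (19) tends to zero. Then $v_m$ is bounded in $H^2$. Pass to a subsequence along which $v_m\rightharpoonup v$ in $H^2$, $k_m\to k\in J$, and each $y^m_i$ either converges or tends to infinity.

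Since $\langle x\rangle^{-1}:H^2\to L^2$ is compact, $v\ne0$. In the limit $(-\frac12\Delta+U)v=\frac12k^2v$, where $U$ is a finite sum of translates of $V$. This contradicts Kato's theorem and proves (19).

Apply (19) in the variable $x_n$, with $y_i=x_n-z_i$. These points depend only on $x_1,\dots,x_{n-1}$. Integrating over those variables and using (16), we get

$$\|\langle z_j\rangle^{-1}\phi\|^2\le\theta\|\phi\|^2+C_{n,\theta}\|L_n\phi\|^2,\qquad\phi\in\operatorname{Dom}L_n.\tag{20}$$

Now let $\Psi\in\mathfrak h$ be a unit vector and put $\phi=I_n^*R_s^*\Psi$. Then $\|\phi\|^2\le n!$. For $g\in\operatorname{Dom}L_n$, (17) gives $\|I_n(L_ng)-\varepsilon KI_n(g)\|\le C_n\sqrt\varepsilon\|g\|$. Since $R_s$ and $KR_s$ have norm at most $1$,

$$|\langle\phi,L_ng\rangle|=|\langle\Psi,R_sI_n(L_ng)\rangle|\le C_n\sqrt\varepsilon\,\|g\| .$$

As $L_n$ is self-adjoint, $\phi\in\operatorname{Dom}L_n$ and $\|L_n\phi\|\le C_n\sqrt\varepsilon$. By (20),

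$$\limsup_{\varepsilon\to0}\|\langle z_j\rangle^{-1}I_n^*R_s^*\|^2\le\theta\,n!\,.$$

Let $\theta\to0$ and take adjoints. ∎

### 5.4 Only the identity permutation survives

Let $g'_n$, $\Phi'$, $K'$ and $R'_{s'}$ be defined as above, with $p'$ in place of $p$ and some $s'\ge s_{\min}$ in place of $s$. We use the same $\eta$.

**Lemma 6.** *Let $b\in\mathcal S(\mathbb R^3)$ or $b\equiv1$. For each $n$, the inner product $\langle I_n(g_n'),b(p+D)I_n(g_n)\rangle$ converges as $\varepsilon\to0$ to*

$$\Lambda_n^\eta=\int_{(S^2)^n}b(k\omega_n)\prod_{j=1}^n\frac{k|f(\omega_j,\omega_{j-1})|^2\,d\omega_j}{s+s'+2\eta j^2+\sigma(\omega_j)-ik\,\xi\cdot(\omega_j-\omega_0)} .$$

*Moreover $|\Lambda_n^\eta|\le4^{-n}\|b\|_\infty$.*

**Proof.** The case $n=0$ is trivial, so let $n\ge1$. The operator $b(p+D)$ acts as $b(-i\nabla)$ on the last factor of $g_n$. Write $b(-i\nabla)$ as a superposition of translations. Lemma 3(b) then shows that we may replace it by multiplication by $b(k\omega_n)$, with an error $O(\sqrt\varepsilon)$.

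Put $Z=\varepsilon z$ and $Y_j=\varepsilon x_j$. By (6),

$$\varepsilon^{-3n/2}g_n(Z/\varepsilon)=e^{iS_p(Z)/\varepsilon}\big(M(Z)+o(1)\big)\quad\text{in }L^2(dZ),$$

where

$$S_p(Z)=\sum_{j=1}^n\big(|p||Y_j|-p\cdot Y_j\big),\qquad M(Z)=\prod_{j=1}^n\frac{f(\omega_j,\omega_{j-1})}{|Y_j|}\,e^{-(s_j+\gamma(\omega_j))|Y_j|/k}.$$

Indeed, the convergence holds pointwise and is dominated by $\prod_jC|Y_j|^{-1}e^{-|Y_j|/C}\in L^2$. The same holds for $g_n'$, with $S_{p'}$ and an amplitude $M'$. Also, pointwise,

$$(S_p-S_{p'})/\varepsilon\to\Theta(Z):=\sum_j|Y_j|\,\xi\cdot(\omega_j-\omega_0).$$

So the term of the permutation $\pi$ in (8) equals

$$\int e^{i(S_p(Z)-S_p(Z_\pi))/\varepsilon}\,\big(e^{i\Theta}\overline{M'}\big)(Z_\pi)\,b(k\omega_n)M(Z)\,dZ+o(1).\tag{21}$$

The amplitude here is a fixed $L^1$ function.

For $\pi=\mathrm{id}$ the phase vanishes. Substituting $Y_j=k\tau_j\omega_j$ and integrating over $\tau_j>0$ gives $\Lambda_n^\eta$. Cauchy–Schwarz and (14) give the stated bound.

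Let $\pi\ne\mathrm{id}$. The limiting phase $S_{p_*}(Z)-S_{p_*}(Z_\pi)$ is real analytic on the connected open set where $0,Z_1,\dots,Z_n$ are distinct. It is homogeneous of degree one.

This phase is not identically zero. At the point $Z_j=(n+1-j)p_*$, all flights of $Z$ point along $p_*$, whereas some flight of $Z_\pi$ points the opposite way. So $S_{p_*}(Z)=0<S_{p_*}(Z_\pi)$ there.

The limiting phase is therefore non-constant, and its gradient is non-zero on an open set of full measure. Approximate the amplitude in $L^1$ by a smooth function with compact support in that set. On this support the phases converge in $C^2$. One integration by parts shows that (21) tends to zero. ∎

### 5.5 The approximation

**Proposition 7.** *We have*
$$\limsup_{\varepsilon\to0}\big\|(s+\gamma(\omega_0))R_s1-\Phi\big\|\le6\eta .$$

**Proof.** Apply $R_s$ to (18) and use Lemma 4:

$$\Phi-(s+\gamma(\omega_0))R_s1=-\eta\sum_nn^2R_sI_n(g_n)+i\sum_nR_sI_n\Big(\sum_{j=1}^n\langle z_j\rangle^{-1}A_{n,j}+\sqrt\varepsilon\,B_n\Big).$$

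Each term of the second sum tends to zero by Lemmas 4 and 5. Its norm is at most $C(n+s_{n+1})\sqrt{n!}\,\beta_{n-2}$, which is summable by (14). So the second sum tends to zero.

Lemma 6 with $b\equiv1$, $\xi=0$ and $s'=s$ gives $\lim_{\varepsilon\to0}\|I_n(g_n)\|\le2^{-n}$. Also $\|I_n(g_n)\|\le\sqrt{n!}\,\beta_n$. By dominated convergence, the first sum contributes at most $\eta\sum_nn^22^{-n}=6\eta$ in the limit. ∎

## 6. Proof of Proposition 2 when $p_*\neq0$

Put $v(t)=e^{-itK}1$, $v'(t)=e^{-itK'}1$ and

$$Q_\varepsilon(t',t)=\langle v'(t'),b(p+D)v(t)\rangle,\qquad\chi(t)=e^{-it\xi\cdot p_*}\,\mathbf E_{p_*}\big[e^{i\xi\cdot X_t}b(P_t)\big].$$

We have $F_\varepsilon(p)=e^{it(|p'|^2-|p|^2)/(2\varepsilon)}Q_\varepsilon(t,t)$, and the exponential tends to $e^{it\xi\cdot p_*}$. So we must show that $Q_\varepsilon(t,t)\to\chi(t)$. Let $\gamma_0$ be the limit of $\gamma(\omega_0)$.

**Step 1: Laplace transforms converge.** Let $s,s'\ge s_{\min}$. By orthogonality, Lemma 6 and (14),
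$$\langle\Phi',b(p+D)\Phi\rangle\to\sum_n\Lambda_n^\eta .$$
Apply Proposition 7 to both $\Phi$ and $\Phi'$. Then let $\eta\to0$, using $|\Lambda_n^\eta|\le4^{-n}\|b\|_\infty$. We obtain

$$\int_0^\infty\!\!\int_0^\infty e^{-s't'-st}Q_\varepsilon\,dt'dt=\langle R'_{s'}1,b(p+D)R_s1\rangle\longrightarrow\frac{\sum_n\Lambda_n^0}{(s'+\bar\gamma_0)(s+\gamma_0)}.\tag{22}$$

Since $\langle1,\Phi\rangle=1$, Proposition 7 also gives

$$\langle1,R_s1\rangle\to(s+\gamma_0)^{-1}.\tag{23}$$

**Step 2: the weak limit.** A path of the random flight with directions $\omega_0,\dots,\omega_n$ and flight times $\tau_0,\dots,\tau_n$ contributes to $\chi(\tau_0+\dots+\tau_n)$ with density

$$b(k\omega_n)\prod_{j=0}^ne^{-\tau_j[\sigma(\omega_j)-ik\xi\cdot(\omega_j-\omega_0)]}\prod_{j=1}^nk|f(\omega_j,\omega_{j-1})|^2 .$$

So the Laplace transform of $\chi$ at $s+s'$ is $(s+s'+\sigma(\omega_0))^{-1}\sum_n\Lambda_n^0$. Define the bounded continuous function

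$$Q(t',t)=\chi(\tau)\,e^{-\bar\gamma_0(t'-\tau)-\gamma_0(t-\tau)},\qquad\tau=\min(t,t').$$

Splitting the quadrant into $t>t'$ and $t<t'$, we find that its Laplace transform is

$$\frac{\sum_n\Lambda_n^0}{s+s'+\sigma(\omega_0)}\Big(\frac1{s+\gamma_0}+\frac1{s'+\bar\gamma_0}\Big).$$

This equals the limit in (22), because $\gamma_0+\bar\gamma_0=\sigma(\omega_0)$.

By uniqueness of Laplace transforms, the functions $e^{-s't'-st}$ with $s,s'\ge s_{\min}$ span a dense subspace of $L^1(\mathbb R_+^2)$. Since $|Q_\varepsilon|\le\|b\|_\infty$, it follows that $Q_\varepsilon\to Q$ weak-$*$ in $L^\infty(\mathbb R_+^2)$.

**Step 3: pointwise convergence.** For $|\tau|\le1/s$ and $\kappa\in\mathbb R$,
$$|e^{-i\tau\kappa}-1|^2\le\min(4,\kappa^2/s^2)\le\frac{5\kappa^2}{s^2+\kappa^2}.$$
The spectral theorem and (23) give, uniformly in $t$ and $|\tau|\le1/s$,

$$\|v(t+\tau)-v(t)\|^2\le5\big(1-s\operatorname{Re}\langle1,R_s1\rangle\big)\le5|\gamma_0|/s+o(1).$$

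The same holds for $v'$. So $Q_\varepsilon(t,t)$ differs from the average of $Q_\varepsilon$ over the square $[t,t+1/s]^2$ by $O(s^{-1/2})+o(1)$. By Step 2, this average converges to the average of $Q$ over the same square. Letting $\varepsilon\to0$ and then $s\to\infty$ gives

$$Q_\varepsilon(t,t)\to Q(t,t)=\chi(t).$$

This proves Proposition 2, and with it Theorem 1. ∎
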